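\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\title{Independent sets in random subgraphs of the hypercube: the full range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kronenberg and Spinka found an asymptotic expansion for the expected number of independent sets in the percolated hypercube $Q_{d,p}$ when $p\ge C d^{-1/3}\log d$, and this range was later widened to $p\ge Cd^{-1/2}\log^{3/2}d$. We prove their formula for all $p\in[0,1]$, with a smaller error term. For the hard-core model at bounded fugacity $\lambda$, we determine the expected partition function up to a factor $1+o(1)$ whenever $\lambda p\ge C/d$, which is optimal up to the value of $C$. We also locate the exact point of the window $\lambda p=\Theta(1/d)$ at which the even-odd symmetry breaks. For the hard-core model on the hypercube itself, this point is $\lambda=e/d$. The main new tool is a Gaussian domination inequality, obtained from a reflection of the hypercube and the FKG inequality.
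\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

Write $i(G)$ for the number of independent sets of a graph $G$, and $Q_d$ for the $d$-dimensional hypercube. Korshunov and Sapozhenko~\cite{KoSa} proved that $i(Q_d)=(1+o(1))2\sqrt e\cdot 2^{2^{d-1}}$, and Jenssen and Perkins~\cite{JP} developed this into a full asymptotic expansion.

Kronenberg and Spinka~\cite{KS} took up the same problem for the graph $Q_{d,p}$, in which every edge of $Q_d$ is present independently with probability $p$. They obtained an expansion of $\E i(Q_{d,p})$ for $p\ge Cd^{-1/3}\log d$, and asked how far down in $p$ it remains valid. Jenssen, Malekshahian and Park~\cite{JMP} pointed out that their refined container lemma reaches $d^{-1/2}$ up to logarithmic factors. The widest range we know of is $p\ge Cd^{-1/2}\log^{3/2}d$, due to Geisler, Kang, Sarantis and Wdowinski~\cite{GKSW}.

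Our first result removes the hypothesis on $p$ from \cite[Theorem~1.1]{KS}.

\begin{thm}\label{thm:main}
Uniformly in $p\in[0,1]$,
\[ \E i(Q_{d,p})=2\cdot 2^{2^{d-1}}\exp\Big[\tfrac12(2-p)^d+\Big(a(p)\tbinom d2-\tfrac14\Big)2^d(1-\tfrac p2)^{2d}+O\Big((1+pd)^4\,2^d(1-\tfrac p2)^{3d}\Big)\Big], \]
where $a(p):=\frac{(1+(1-p)^2)^2}{(2-p)^4}-\frac14$.
\end{thm}

The error term in~\cite{KS} has $d^4$ in place of $(1+pd)^4$. With the smaller error, the formula is informative as soon as $pd$ exceeds a large constant. Bounded $pd$ is the subject of Theorem~\ref{thm:window} below. Since $a(p)=O(p^2)$, we get in particular that
\begin{equation}\label{eq:simple}
\E i(Q_{d,p})=2\cdot2^{2^{d-1}}\exp\big[\tfrac12(2-p)^d(1+o(1))\big]\qquad\text{whenever }pd\to\infty .
\end{equation}
No condition of the form $p\ge C/d$ suffices for~\eqref{eq:simple}. Indeed, if $pd$ tends to a large constant, then the second term in Theorem~\ref{thm:main} dominates the error and has the same order as the first term.

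It was also asked in \cite[Section~6]{KS} whether~\eqref{eq:simple} describes the typical value of $i(Q_{d,p})$. It does, in the same range.

\begin{cor}\label{cor:typical}
If $pd\to\infty$, then with high probability $i(Q_{d,p})=2\cdot2^{2^{d-1}}\exp[\frac12(2-p)^d(1+o(1))]$.
\end{cor}

For constant $p$ above an explicit threshold, much finer information on the distribution of $i(Q_{d,p})$ is given in~\cite{KS,CGW1,CGW2}.

\subsection{The hard-core model}

Let $Z(G,\lambda):=\sum_I\lambda^{|I|}$, where the sum is over the independent sets of $G$. We fix an arbitrary constant $\lambda_0\ge1$ and assume throughout that $0<\lambda\le\lambda_0$. Put
\[ n:=2^{d-1},\qquad q:=1-p,\qquad \kappa:=\frac{\lambda pd}{1+\lambda},\qquad \alpha:=1-\frac\kappa d=\frac{1+\lambda q}{1+\lambda}. \]
Let $\cE$ and $\cO$ be the even and odd sides of $Q_d$, and let $d_A(u)$ be the number of neighbors of $u$ in a set $A$. Define
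\[ \Xi(z):=\sum_{A\subset\cE}z^{|A|}\prod_{u\in\cO}\frac{1+\lambda q^{d_A(u)}}{1+\lambda},\qquad L_j:=\lambda^j\cdot[z^j]\log\Xi(z). \]
For $j\le d/10$, the number $L_j$ is the total weight of the clusters of size $j$ in the expansions of~\cite{JP,KS}. Any two vertices at distance two have exactly two common neighbors, and this gives
\begin{equation}\label{eq:L12}
L_1=\lambda n\alpha^d,\qquad L_2=\frac{\lambda^2n\alpha^{2d}}2\left[\binom d2\left(\frac{(1+\lambda)^2(1+\lambda q^2)^2}{(1+\lambda q)^4}-1\right)-1\right].
\end{equation}

\begin{thm}\label{thm:hardcore}
There is a constant $C=C(\lambda_0)$ such that for $\lambda p\ge C/d$,
\begin{equation}\label{eq:full}
\E Z(Q_{d,p},\lambda)=2(1+\lambda)^{n}\exp\Big[\sum_{1\le j\le d/10}L_j+O(\kappa^{-d/5})\Big],
\end{equation}
and for $1\le j\le d/10$,
\begin{equation}\label{eq:Lj}
|L_j|\le C^j\lambda n\,\kappa^{2j-2}\alpha^{j(d-j+1)} .
\end{equation}
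Consequently, for every fixed $k\ge1$,
\begin{equation}\label{eq:k}
\E Z(Q_{d,p},\lambda)=2(1+\lambda)^{n}\exp\Big[L_1+\dots+L_k+O_k\big(\lambda n\kappa^{2k}\alpha^{(k+1)d}\big)\Big].
\end{equation}
\end{thm}

The theorem is new already for $p=1$. In that case it shows that Galvin's formula
\[ Z(Q_d,\lambda)=2(1+\lambda)^{2^{d-1}}\exp\Big[\tfrac\lambda2\big(\tfrac2{1+\lambda}\big)^d(1+o(1))\Big] \]
holds whenever $\lambda d\to\infty$. Galvin~\cite{Galvin} conjectured that his asymptotics persist down to $\lambda=1/d$, up to logarithmic factors.

\subsection{The positive-temperature model and its critical point}

Let $\mu$ be the probability measure on configurations $\sigma\in\{0,1\}^{V(Q_d)}$ given by
\[ \mu(\sigma):=\frac{\lambda^{|\sigma|}q^{e(\sigma)}}Z , \]
where $|\sigma|$ is the number of occupied vertices, $e(\sigma)$ is the number of edges they span, and $0^0=1$. This is an antiferromagnetic Ising model, and for $p=1$ it is the hard-core model on $Q_d$. A set spanning $k$ edges of $Q_d$ is independent in $Q_{d,p}$ with probability $q^k$. Hence, as observed in \cite[Proposition~1.7]{KS},
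\[ Z=\E Z(Q_{d,p},\lambda). \]
We write $A\subset\cE$ and $B\subset\cO$ for the sets of occupied even and odd vertices.

The factor $2$ in~\eqref{eq:full} reflects the fact that one of $A$ and $B$ is much larger than the other. The next result identifies where this imbalance first appears. For $\ell\ge0$, define
\[ \theta_*(\ell):=s^2e^s,\qquad\text{where $s\ge1$ solves }(s-1)e^s=\ell. \]

\begin{thm}\label{thm:window}
Suppose that $\lambda\to\ell\in[0,\lambda_0]$ and $\lambda pd\to\theta\in(0,\infty)$. Then $\log Z=\lambda n(\max\Phi+o(1))$, where
\[ \Phi(y):=-y\log y-\frac{(1-\ell y)\log(1-\ell y)}\ell+\frac{\log(1+\ell e^{-\theta y})}\ell,\qquad 0\le y<1/\ell, \]
which is read as $y-y\log y+e^{-\theta y}$ when $\ell=0$. Furthermore, under $\mu$, the ratio $\big||A|-|B|\big|/(\lambda n)$ converges in probability to a constant, and this constant is positive if and only if $\theta>\theta_*(\ell)$.
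\end{thm}

For $\lambda=1$, the critical point is $p=\theta_*(1)/d$, with $\theta_*(1)\approx5.87$. Since $\theta_*(0)=e$, the critical fugacity of the hard-core model on $Q_d$ is $(1+o(1))e/d$. Absence of order below this value follows from the work of Weitz~\cite{Weitz}. Order was previously known for $\lambda\ge Cd^{-1}\log d$, by a recent theorem of Hadas and Peled~\cite{HP}.

\subsection{Proof outline}

The works~\cite{Galvin,JP,KS,JMP,GKSW} rule out large regions of the wrong phase with Sapozhenko's container method~\cite{Sap}, and it is this step that restricts the parameters. We rule them out with a concentration inequality instead. Theorem~\ref{thm:GD} says that the average of the spins over any fixed large subset of $\cE$ is very close to their average over all of $\cE$. It is modeled on the Gaussian domination bounds of Fr\"ohlich, Simon and Spencer~\cite{FSS}, and uses a reflection through sites as in~\cite{FILS}, but its proof is different from theirs. Given the spins on a mirror hyperplane, the two sides are independent and identically distributed. The spins on the mirror are noisy measurements of their neighbors on the two sides, and the FKG inequality converts this into concentration of each side given the mirror.

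The constant in this inequality is $d^{O(1)}e^{O(\kappa)}$, which is small compared to $2^d$ in the range not covered by~\cite{KS}. This allows us to show that, with overwhelming probability, one of $A$ and $B$ is sparse around \emph{every} vertex. Here we use a simple fingerprint argument in the manner of Kleitman and Winston~\cite{KW}, together with a descent from large scales to small ones.

Finally, we compute the total weight of the sparse sets. The polymers of~\cite{JP,KS} percolate when $\lambda p$ is of order $1/d$, so we work with the Kirkwood--Salsburg equations (see \cite[Chapter~4]{Ruelle}) in place of the Koteck\'y--Preiss criterion.

\subsection{Notation}

The constants $C,c>0$, and those implicit in $O(\cdot)$, depend only on $\lambda_0$. We assume that $d$ is large in terms of $\lambda_0$. We write $S_j(x)$ for the set of vertices at distance exactly $j$ from $x$. A set is \textbf{$k$-linked} if it is connected in the graph joining vertices at distance at most $k$.

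Let $Pf(v):=\frac1d\sum_{u\sim v}f(u)$. Norms $\|f\|_r$ are taken with respect to counting measure. For a function $f$ on $\cE$ or on $\cO$, we write $\bar f$ for its average over that side. Let $\bar\lambda:=\lambda/(1+\lambda)$. For $A\subset\cE$ and $u\in\cO$, define
\[ b_A(u):=\frac{1-q^{d_A(u)}}{1+\lambda q^{d_A(u)}},\qquad \pi_A(u):=\bar\lambda(1-b_A(u))=\frac{\lambda q^{d_A(u)}}{1+\lambda q^{d_A(u)}},\qquad \psi(A):=\sum_{u\in\cO}\log(1+\lambda b_A(u)). \]
Thus $b_A(u)$ measures the extent to which $A$ blocks $u$. All definitions made for subsets of $\cE$ are also used for subsets of $\cO$, with the two sides exchanged.

\subsection{Preliminaries}

Given $A$, the odd spins are independent under $\mu$, with means $\pi_A(u)$. Summing over them gives
\[ \Xi(z)=\sum_{A\subset\cE}z^{|A|}e^{-\psi(A)},\qquad Z=(1+\lambda)^n\,\Xi(\lambda),\qquad \mu(A)=\frac{\lambda^{|A|}e^{-\psi(A)}}{\Xi(\lambda)} . \]
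Both $b_A$ and $\psi(A)$ increase with $A$, and $\psi$ is additive over $2$-linked components. Moreover,
\begin{equation}\label{eq:b}
0\le b_A\le\min\{1,p\,d_A\},\qquad \psi(A)\ge\bar\lambda\|b_A\|_1 .
\end{equation}
For every $v\in\cE$,
\begin{equation}\label{eq:insert}
\E\big[q^{d_B(v)}\mid A\big]=\prod_{u\sim v}(1-p\pi_A(u))\le e^{-\kappa(1-Pb_A(v))},
\end{equation}
and when $v\notin A$ the product equals $e^{\psi(A)-\psi(A\cup\{v\})}$.

The steps of a closed walk in $Q_d$ can be matched into pairs of equal direction. Therefore
\begin{equation}\label{eq:walk}
\|P^j(x,\cdot)\|_2^2=P^{2j}(x,x)\le(2j-1)!!\,d^{-j}\le(j/d)^j .
\end{equation}
H\"older's inequality in an eigenbasis of $P$ gives, for every integer $t\ge1$,
\begin{equation}\label{eq:interp}
\|Pf\|_2^2\le\big(\|f\|_2^2\big)^{1-1/t}\big(\|P^tf\|_2^2\big)^{1/t}.
\end{equation}

For a random variable $X$, let $\|X\|_*$ be the least $\tau\ge0$ such that $\E e^{sX}\le e^{s^2\tau^2/2}$ for all $s\in\R$. This satisfies the triangle inequality by H\"older's inequality, and does not increase under conditional expectation by Jensen's inequality. Also $\Pr(|X|>a)\le2\exp(-a^2/(2\|X\|_*^2))$. We use the following standard facts.
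\begin{itemize}
\item \emph{Bounded differences}~\cite{McD}. If $X$ is a function of independent variables, the $i$-th of which can change $X$ by at most $c_i$, then $\|X-\E X\|_*^2\le\frac14\sum_ic_i^2$.
\item \emph{Finner's inequality}~\cite{Finner}. If $Y_1,\dots,Y_k\ge0$ are functions of independent variables, each of which affects at most $r$ of the $Y_i$, then $\E\prod_iY_i\le\prod_i(\E Y_i^r)^{1/r}$. If also $Y_i\in[0,1]$, it follows from Hoeffding's lemma that $\|\sum_i(Y_i-\E Y_i)\|_*^2\le kr/4$.
\item \emph{The FKG inequality}~\cite{FKG}. Order configurations so that occupying an even vertex or vacating an odd vertex is an increase. Then $\mu$ is log-supermodular, so increasing functions are positively correlated under $\mu$, even after conditioning on the spins in any set.
\item In a graph of maximum degree $D$, a given vertex lies in at most $(eD)^{s-1}$ connected sets of size $s$ (see, e.g., \cite{JP}).
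\end{itemize}

\subsection{Organization}

Section~\ref{sec:GD} proves the Gaussian domination inequality. Section~\ref{sec:expansion} develops the expansion and proves Theorems~\ref{thm:main} and~\ref{thm:hardcore} and Corollary~\ref{cor:typical}, assuming one proposition whose proof is given in Section~\ref{sec:sparse}. Theorem~\ref{thm:window} is proved in Section~\ref{sec:window}, and Section~\ref{sec:open} lists some problems that remain open.

\section{Gaussian domination}\label{sec:GD}

In this section $p\in(0,1]$ is arbitrary, and
\[ \gamma:=\frac{\lambda p\,\alpha^d}{(1+\lambda)^3}. \]

\begin{thm}\label{thm:GD}
Let $\sigma$ be sampled from $\mu$. For every $h\colon\cE\to\R$,
\[ \Big\|\sum_{v\in\cE}h_v\Big(\sigma_v-\frac{|A|}n\Big)\Big\|_*\le\frac{2d^2}\gamma\|h\|_2 . \]
\end{thm}

Fix two coordinates $i\ne j$. Write $V_{ab}:=\{x:x_i=a,\ x_j=b\}$ and $v':=v+e_i+e_j$, with addition modulo $2$. The main step is the following lemma.

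\begin{lemma}\label{lem:reflect}
Let $W\subset V_{10}\cap\cE$ be a set whose vertices are at distance at least $4$ from one another, and let $h\colon W\to[0,\infty)$. Then $\|\sum_{v\in W}h_v(\sigma_v-\sigma_{v'})\|_*\le\|h\|_2/\gamma$.
\end{lemma}

\begin{proof}
Let $y$, $L$ and $R$ be the restrictions of $\sigma$ to $V_{00}\cup V_{11}$, $V_{10}$ and $V_{01}$, respectively. There are no edges between $V_{10}$ and $V_{01}$, and exchanging the coordinates $i$ and $j$ fixes $V_{00}\cup V_{11}$ pointwise. Thus, given $y$, the variables
\[ Y:=\sum_{v\in W}h_v\sigma_v\qquad\text{and}\qquad Y':=\sum_{v\in W}h_v\sigma_{v'} \]
are independent and identically distributed.

For $v\in W$, consider the odd vertex $u=v+e_i\in V_{00}$. Its neighbors are $v$, $v'$ and $d-2$ vertices of $V_{00}$. Form the star consisting of $u$ and these $d-2$ vertices. The stars of different $v\in W$ are disjoint and non-adjacent, so they are independent given the spins outside all stars. Summing over the leaves $w$, we find that the conditional probability that $\sigma_u=1$ is
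\[ f_v=\frac{x_v}{1+x_v},\qquad\text{where}\qquad x_v:=\lambda q^{\sigma_v+\sigma_{v'}}\prod_w\frac{1+\lambda qc_w}{1+\lambda c_w}. \]
Here $c_w$ is $q$ raised to the number of occupied neighbors of $w$ other than $u$. By bounded differences,
\begin{equation}\label{eq:measure}
\Big\|\sum_{v\in W}h_v(\sigma_{v+e_i}-f_v)\Big\|_*\le\tfrac12\|h\|_2 .
\end{equation}

Regard $f_v$ as a function on all of $\{0,1\}^{V(Q_d)}$, defined by the formula above. The product over $w$ lies in $[\alpha^d,1]$, depends only on odd spins, and does not decrease when an odd vertex becomes occupied. Hence $f_v$ is decreasing in the FKG order. Changing $\sigma_v$ from $0$ to $1$ multiplies $x_v\le\lambda$ by $q$, and so lowers $f_v$ by at least $\lambda p\alpha^d(1-\sigma_{v'})/(1+\lambda)^2$. Define
\[ G(y,L):=\sum_{v\in W}h_v\Big(\sigma_{v+e_i}-\sum_R\mu(R\mid y)f_v(y,L,R)\Big). \]
This is the conditional expectation, given $(y,L)$, of the sum in~\eqref{eq:measure}. So $\|G\|_*\le\frac12\|h\|_2$. The spins $\sigma_{v+e_i}$ are part of $y$, and $\mu(\sigma_{v'}=0\mid y)\ge1/(1+\lambda)$. It follows that, for each fixed $y$, both $Y$ and $G-\gamma Y$ are increasing functions of $L$.

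Let $\varphi_y(s):=\E[e^{s(Y-\E[Y\mid y])}\mid y]$. For $s$ of either sign, the FKG inequality and Jensen's inequality give
\[ \E[e^{sG}\mid y]\ge\E[e^{s\gamma Y}\mid y]\;\E[e^{s(G-\gamma Y)}\mid y]\ge\varphi_y(s\gamma)\,e^{s\E[G\mid y]} . \]
Multiply the inequalities for $s$ and $-s$, and use that $\varphi_y(s/2)\le\varphi_y(s)^{1/2}$. This yields
\[ \E\big[e^{s\gamma(Y-Y')/2}\mid y\big]=\varphi_y(\tfrac{s\gamma}2)\,\varphi_y(-\tfrac{s\gamma}2)\le\sqrt{\E[e^{sG}\mid y]\,\E[e^{-sG}\mid y]}\le\E[\cosh(sG)\mid y]. \]
Taking expectations, we conclude that $\frac\gamma2\|Y-Y'\|_*\le\|G\|_*\le\frac12\|h\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GD}]
By translation invariance, Lemma~\ref{lem:reflect} holds with any $V_{ab}$ in place of $V_{10}$. It also holds for $h\le0$. Color $\cE$ with at most $d^2$ colors so that vertices at distance two receive different colors. Then split $h$ into at most $8d^2$ parts according to the color, the subcube $V_{ab}$ and the sign. The triangle inequality and the Cauchy--Schwarz inequality give
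\[ \Big\|\sum_{v\in\cE}h_v(\sigma_v-\sigma_{v+e_i+e_j})\Big\|_*\le\frac{3d}\gamma\|h\|_2 . \]
Every $x\in\cE$ is a sum of at most $d/2$ vectors of the form $e_i+e_j$. By telescoping, we obtain $\|\sum_vh_v(\sigma_v-\sigma_{v+x})\|_*\le2d^2\|h\|_2/\gamma$. The theorem follows by averaging over $x\in\cE$.
\end{proof}

We use the theorem only through the next corollary. Let $t$ be the smallest even integer with $t\ge80(1+\kappa/\log d)$, so that
\begin{equation}\label{eq:t}
t\le82\cdot\frac{\kappa+\log d}{\log d}.
\end{equation}
Call a set $A\subset\cE$ \textbf{flat} if $|P^tb_A(u)-\bar b_A|\le e^{-\kappa}/d$ for all $u\in\cO$.

\begin{cor}\label{cor:flat}
If $1/d\le\kappa\le d^{3/4}$, then $\mu(A\text{ is not flat})\le e^{-d^3}$.
\end{cor}

\begin{proof}
Fix $u\in\cO$ and apply Theorem~\ref{thm:GD} on the odd side with $h=P^t(u,\cdot)$. The conditional expectation of the resulting sum given $A$ is $-\bar\lambda(P^tb_A(u)-\bar b_A)$. We have $\bar\lambda\ge\kappa/d\ge d^{-2}$ and $\gamma\ge cd^{-2}e^{-2\kappa}$. Since $t\le d^{3/4}$, \eqref{eq:walk} gives $\|h\|_2^2\le d^{-t/4}\le d^{-20}e^{-20\kappa}$. Hence
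\[ \|P^tb_A(u)-\bar b_A\|_*\le Cd^{-4}e^{-8\kappa}. \]
So the condition fails at $u$ with probability at most $2e^{-cd^6}$, and a union bound finishes the proof.
\end{proof}

\section{Cluster expansion}\label{sec:expansion}

Call a set $A\subset\cE$ \textbf{sparse} if
\[ |A\cap S_2(x)|\le\frac d{4p}\qquad\text{for all }x\in\cE . \]
Let $\cD$ be the family of sparse sets, which is closed under taking subsets. Put $\Xi_\cD(z):=\sum_{A\in\cD}z^{|A|}e^{-\psi(A)}$ and $m:=\lfloor d/10\rfloor$. Theorem~\ref{thm:hardcore} rests on two propositions.

\begin{prop}\label{prop:sparse}
If $C\le\kappa\le d^{3/4}$, then $\mu(A\in\cD)=\frac12+O(\kappa^{-d/5})$.
\end{prop}

\begin{prop}\label{prop:expansion}
If $\kappa\ge C$, then~\eqref{eq:Lj} holds and $\log\Xi_\cD(\lambda)=\sum_{j=1}^mL_j+O(e^{-\kappa d/40})$.
\end{prop}

The first is proved in Section~\ref{sec:sparse}. We now prove the second.

\subsection{The Kirkwood--Salsburg kernel}

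Assume that $\kappa\ge C$, and put
\[ \xi:=\frac1{\kappa pd},\qquad\text{so that}\qquad \xi\le1\quad\text{and}\quad\frac\lambda\xi=(1+\lambda)\kappa^2 . \]
For each non-empty $S\subset\cE$, choose a vertex $v\in S$ and write $S':=S\setminus\{v\}$. Define numbers $K(S,T)$, for $T\subset\cE\setminus S'$, by M\"obius inversion from the identities
\begin{equation}\label{eq:K}
\1_{\{v\notin X\}}\,e^{\psi(S'\cup X)-\psi(S\cup X)}=\sum_{T\subset X}K(S,T),\qquad X\subset\cE\setminus S'.
\end{equation}

\begin{lemma}\label{lem:kernel}
There is a constant $C_1=C_1(\lambda_0)$ such that $\sum_T|K(S,T)|\,\xi^{|T|}\le C_1\alpha^{d-2|S'|}$ for all $S\neq\emptyset$.
\end{lemma}

\begin{proof}
Let $r(s):=1-\lambda pq^s/(1+\lambda q^s)$, and let $\Delta$ be the forward difference operator. We first show that for all integers $s\ge0$ and $k\ge1$,
\begin{equation}\label{eq:diff}
|\Delta^kr(s)|\le3\lambda p\,\big(4\min\{1,kp\}\big)^k .
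\end{equation}
If $kp\ge\frac12$, this follows from $0\le1-r\le\lambda p$. Otherwise $q=e^{-\beta}$ with $\beta\le2p$. For complex $s$ within distance $1/\beta$ of $[0,\infty)$, the number $q^s$ has positive real part and modulus at most $e$, so that $|1-r(s)|\le e\lambda p$. Cauchy's estimate gives $|r^{(k)}|\le e\lambda p\,k!\beta^k$ on $[0,\infty)$, and~\eqref{eq:diff} follows from the mean value theorem.

Let $J$ be a random variable with $\Pr(J=k)=2^{-k}$ for $k\ge1$, and let $\zeta:=8\min\{1,pJ\}$. Then~\eqref{eq:diff} gives $|\Delta^kr(s)|\le3\lambda p\,\E\zeta^k$. Since $r(s)\ge1/(1+\lambda_0)$, we get for integers $N\ge0$ that
\[ \tilde r_s(N):=\sum_{k\ge0}\binom Nk|\Delta^kr(s)|\le r(s)\Big(1+\frac{C\kappa}d\,\E_\zeta\big[(1+\zeta)^N-1\big]\Big). \]
Squaring, and using $\kappa\le d$ and Jensen's inequality,
\[ \tilde r_s(N)^2\le r(s)^2\Big(1+\frac{C\kappa}d\,\E_\zeta\big[(1+\zeta)^{2N}-1\big]\Big). \]
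Now let $N$ be binomial, with at most $d$ trials and success probability $\xi$. As $\zeta\le8$, we have $\E_N(1+\zeta)^{2N}\le e^{10d\xi\zeta}\le e^{80J/\kappa}$. Since $\E e^{80J/\kappa}\le1+C/\kappa$ for large $\kappa$, we obtain
\begin{equation}\label{eq:square}
\E\,\tilde r_s(N)^2\le r(s)^2(1+C/d).
\end{equation}

Put $s_u:=d_{S'}(u)$. For $X\subset\cE\setminus S$, the left side of~\eqref{eq:K} equals $\prod_{u\sim v}r(s_u+d_X(u))$. By Newton's formula,
\[ r(s_u+d_X(u))=\sum_{T_u\subset X\cap S_1(u)}\Delta^{|T_u|}r(s_u). \]
Expand the product over $u$. If $X$ is random and contains each vertex of $\cE\setminus S$ independently with probability $\xi$, then $\xi^{|\bigcup T_u|}=\Pr(\bigcup T_u\subset X)$. Hence
\[ \sum_T|K(S,T)|\,\xi^{|T|}\le(1+\xi)\,\E\prod_{u\sim v}\tilde r_{s_u}(d_X(u)), \]
where the factor $1+\xi$ accounts for $\1_{\{v\notin X\}}$. Every vertex other than $v$ has at most two neighbors in common with $v$. By Finner's inequality and~\eqref{eq:square}, the expectation is therefore at most $C\prod_{u\sim v}r(s_u)$. Finally, $r\le1$, and $r(s_u)=r(0)=\alpha$ for at least $d-2|S'|$ of the vertices $u$.
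\end{proof}

\subsection{Proof of Proposition~\ref{prop:expansion}}

For a function $f$ on the subsets of $\cE$, let $\|f\|_\xi:=\max_S|f(S)|\xi^{-|S|}$. Consider the formal power series
\[ \rho(S):=\frac1{\Xi(z)}\sum_{A\supset S}z^{|A|}e^{-\psi(A)}=\sum_{j\ge0}\rho_j(S)z^j . \]
We have $\rho_0(S)=\1_{\{S=\emptyset\}}$, and for $j\ge1$ we have $\rho_j(S)=0$ unless $1\le|S|\le j$. Removing $v$ from $A$ and using~\eqref{eq:K} gives $\rho(S)=z\sum_TK(S,T)\rho(S'\cup T)$ for $S\ne\emptyset$. That is,
\begin{equation}\label{eq:KS}
\rho_j(S)=\sum_TK(S,T)\rho_{j-1}(S'\cup T).
\end{equation}
By Lemma~\ref{lem:kernel}, $\|\rho_j\|_\xi\le C_1\xi^{-1}\alpha^{d-2(j-1)}\|\rho_{j-1}\|_\xi$, and so $\|\rho_j\|_\xi\le(C_1/\xi)^j\alpha^{j(d-j+1)}$. Since $z\Xi'(z)/\Xi(z)=\sum_v\rho(\{v\})$, we have $jL_j=\lambda^j\sum_v\rho_j(\{v\})$. This proves~\eqref{eq:Lj}.

Now fix $z\in(0,\lambda]$. Let $\nu$ be the probability measure on $\cD$ proportional to $z^{|A|}e^{-\psi(A)}$, and let $\rho^*(S):=\nu(S\subset A)$. If $A\in\cD$ and $v\notin A$, then $Pb_A(v)\le\frac{2p}d|A\cap S_2(v)|\le\frac12$ by~\eqref{eq:b}. Removing vertices one at a time and using~\eqref{eq:insert}, we get
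\begin{equation}\label{eq:apriori}
\rho^*(S)\le(ze^{-\kappa/2})^{|S|}\qquad\text{for all }S\subset\cE .
\end{equation}
For $S\ne\emptyset$, the argument that led to~\eqref{eq:KS} gives
\[ \rho^*(S)=z\sum_TK(S,T)\rho^*(S'\cup T)-\mathrm{err}(S),\qquad0\le\mathrm{err}(S)\le z\,\nu\big(S'\subset A,\ A\cup\{v\}\notin\cD\big). \]
Suppose that $|S|\le m$. On the last event there is some $x\in S_2(v)$ such that $A\setminus S'$ contains at least $\frac d{4p}-m\ge k:=\lceil\frac d{8p}\rceil$ vertices of $S_2(x)$. There are at most $d^2(4epd)^k$ choices for $x$ and for $k$ such vertices. Using~\eqref{eq:apriori} and $\lambda e^{-\kappa/2}\le\xi$, we obtain
\[ \mathrm{err}(S)\le z\,\xi^{|S|-1}d^2\big(4e\lambda pd\,e^{-\kappa/2}\big)^k\le\frac z\lambda\,\xi^{|S|}e^{-\kappa d/30}. \]

Let $D_j:=\rho^*-\sum_{i=0}^j\rho_iz^i$. We claim that
\begin{equation}\label{eq:Dj}
\|D_j\|_\xi\le\frac z\lambda\big(e^{-\kappa(j+1)/3}+2e^{-\kappa d/30}\big),\qquad0\le j\le m .
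\end{equation}
Note that $D_j(\emptyset)=0$, and that both $\lambda e^{-\kappa/2}/\xi$ and $C_1\lambda\alpha^{d-2m}/\xi$ are at most $e^{-\kappa/3}\le\frac12$. If $|S|>j$, then $D_j(S)=\rho^*(S)$, and the required bound follows from~\eqref{eq:apriori}. This includes the case $j=0$. If $1\le|S|\le j$, then
\[ D_j(S)=z\sum_TK(S,T)D_{j-1}(S'\cup T)-\mathrm{err}(S). \]
By Lemma~\ref{lem:kernel}, this gives $|D_j(S)|\xi^{-|S|}\le e^{-\kappa/3}\|D_{j-1}\|_\xi+\frac z\lambda e^{-\kappa d/30}$. So~\eqref{eq:Dj} follows by induction.

Finally, $z\Xi_\cD'(z)/\Xi_\cD(z)=\sum_v\rho^*(\{v\})$, and therefore
\[ \Big|\log\Xi_\cD(\lambda)-\sum_{j=1}^mL_j\Big|=\Big|\int_0^\lambda\sum_{v\in\cE}D_m(\{v\})\,\frac{dz}z\Big|\le3n\xi e^{-\kappa d/30}=O(e^{-\kappa d/40}). \]
This completes the proof. \qed

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:hardcore}]
The bound~\eqref{eq:Lj} is part of Proposition~\ref{prop:expansion}. For $\kappa\le d^{3/4}$, formula~\eqref{eq:full} follows from Propositions~\ref{prop:sparse} and~\ref{prop:expansion}, since $Z=(1+\lambda)^n\Xi_\cD(\lambda)/\mu(A\in\cD)$.

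For $\kappa>d^{3/4}$ we use the following result of Kronenberg and Spinka \cite[Theorem~3.1 and Lemma~4.1]{KS}, which holds for $\lambda p\ge Cd^{-1/3}\log d$. Take as polymers the $2$-linked sets $A\subset\cE$ whose closure $\{v:S_1(v)\subset\bigcup_{w\in A}S_1(w)\}$ has size at most $\frac34n$, with weights $\lambda^{|A|}e^{-\psi(A)}$. Then $\log Z-\log(2(1+\lambda)^n)$ equals the cluster expansion series of this polymer model, up to $O(\exp(-2^d/d^4))$. Moreover, the clusters of size greater than $m$ contribute at most $2^d\alpha^{d^2/200}\le2^de^{-\kappa d/200}$ in absolute value.

Every $2$-linked subset of $\cE$ of size at most $m$ is a polymer. Thus the polymer partition function with weights $z^{|A|}e^{-\psi(A)}$ agrees with $\Xi(z)$ up to degree $m$, and the clusters of size $j\le m$ sum to $L_j$. This gives~\eqref{eq:full} in the remaining range.

It remains to deduce~\eqref{eq:k}. The ratio of consecutive bounds in~\eqref{eq:Lj} is $C\kappa^2\alpha^{d-2j}\le C\kappa^2e^{-4\kappa/5}$, which is at most $\frac12$ for large $\kappa$. Since $\alpha\ge1/(1+\lambda_0)$, it follows that $\sum_{k<j\le m}|L_j|=O_k(\lambda n\kappa^{2k}\alpha^{(k+1)d})$. This term also absorbs $\kappa^{-d/5}$, because $\lambda n\ge1$, $\alpha^d\ge e^{-C\kappa}$ and $\kappa/\log\kappa\le d/\log d$.
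\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $pd\ge C$, apply~\eqref{eq:k} with $\lambda=1$ and $k=2$, and use~\eqref{eq:L12}. If $pd<C$, then the error term has order $2^d$. In this case $\log\E i(Q_{d,p})$ and all the explicit terms are $O(2^d)$, since $a(p)=O(p^2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:typical}]
By passing to subsequences, we may assume that $(2-p)^d$ is either bounded or tends to infinity. The bounded case is covered by \cite[Theorem~2.1]{KS}, which gives $i(Q_{d,p})=(1+o(1))\,2\cdot2^ne^{(2-p)^d/2}$ with high probability when $(p-\frac23)d\to\infty$.

Suppose that $(2-p)^d\to\infty$. The upper bound follows from~\eqref{eq:simple} and Markov's inequality. For the lower bound, as in \cite[Section~2.1]{KS}, we bound the size of a neighborhood in $Q_{d,p}$ by a sum of degrees. This gives
\[ i(Q_{d,p})\ge2^n\prod_{v\in\cE}(1+2^{-\deg v}). \]
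The variables $\log(1+2^{-\deg v})$, $v\in\cE$, are independent and lie in $[0,1]$. Each has mean $(1-\frac p2)^d-O((1-\frac{3p}4)^d)=(1+o(1))(1-\frac p2)^d$. Their sum thus has mean $(\frac12+o(1))(2-p)^d$ and variance at most its mean, and Chebyshev's inequality finishes the proof.
\end{proof}

\section{One side is sparse}\label{sec:sparse}

Here we prove Proposition~\ref{prop:sparse}. Throughout the section $C\le\kappa\le d^{3/4}$, and in particular $\lambda\ge\bar\lambda\ge1/d$. Fix $\eps=\eps(\lambda_0)\in(0,\frac12)$ with $4\eps\log(e/\eps)\le1/(1+\lambda_0)$. Put
\[ \eta:=\eps/4,\qquad\delta:=e^{-\eta\kappa/8},\qquad\cS:=\{A\subset\cE:\|P^tb_A\|_\infty\le2\delta\}. \]
The family $\cS$ is closed under taking subsets. We shall prove the following three lemmas.

\begin{lemma}\label{lem:dense}
We have $\mu(|A|\le\eps\lambda n\text{ and }|B|\le\eps\lambda n)\le e^{-d^3}$.
\end{lemma}

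\begin{lemma}\label{lem:global}
With probability $1-O(e^{-d^3})$, at least one of $\|P^tb_A\|_\infty$ and $\|P^tb_B\|_\infty$ is at most $2\delta$.
\end{lemma}

\begin{lemma}\label{lem:local}
We have $\mu(A\in\cS\setminus\cD)=O(\kappa^{-d/5})$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
By Lemmas~\ref{lem:global} and~\ref{lem:local}, at least one of $A$ and $B$ is sparse with probability $1-O(\kappa^{-d/5})$. A sparse set $A$ satisfies $|A|\binom d2\le nd/(4p)$, and so $|A|\le n/(pd)\le\lambda n/\kappa\le\eps\lambda n$. By Lemma~\ref{lem:dense}, both sets are sparse with probability at most $e^{-d^3}$. The proposition follows from the symmetry between $A$ and $B$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dense}]
We have
\[ \sum_{A\subset\cE:\ |A|\le\eps\lambda n}\lambda^{|A|}\le\eps^{-\eps\lambda n}(1+\eps\lambda)^n\le\exp\Big(\frac{\lambda n}{4(1+\lambda_0)}\Big). \]
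The total weight of the event is at most the square of this sum, while $Z\ge(1+\lambda)^n\ge e^{\lambda n/(1+\lambda_0)}$.
\end{proof}

\subsection{Fingerprints and the global bound}

For $A\subset\cE$, let
\[ U(A):=\{v\in\cE:Pb_A(v)>1-\eta\}. \]
The \textbf{fingerprint} $T(A)\subset A$ is built as follows. Start from $T=\emptyset$, go through the vertices of $A$ in a fixed order, and add $v$ to the current set $T$ whenever $v\notin U(T)$.

\begin{lemma}\label{lem:finger}
Let $\cA$ be a family of subsets of $\cE$, each of which satisfies $\psi(A)\ge\psi_0$ and $\lambda|U(A)|\le\psi(A)/4$. Then
\[ \sum_{A\in\cA}\lambda^{|A|}e^{-\psi(A)}\le e^{-\psi_0/2}\sum_{T\in\{T(A):\,A\in\cA\}}\big(\lambda e^{-\eta\kappa/4}\big)^{|T|}. \]
\end{lemma}

\begin{proof}
Let $T=T(A)$. By~\eqref{eq:insert}, each added vertex raises $\psi$ by at least $\eta\kappa$, so $\psi(T)\ge\eta\kappa|T|$. By monotonicity, $A\setminus T\subset U(T)\subset U(A)$. Among the members of $\cA$ with fingerprint $T$, let $A_0$ minimize $\psi$. The total weight of these members is at most
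\[ \lambda^{|T|}(1+\lambda)^{|U(A_0)|}e^{-\psi(A_0)}\le\lambda^{|T|}e^{-3\psi(A_0)/4}\le\lambda^{|T|}e^{-\psi(T)/4}e^{-\psi_0/2}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:global}]
Given $A$, the size of $B$ is a sum of independent indicators with mean $\bar\lambda n(1-\bar b_A)$. If $\bar b_A>1-2\eta$, this mean is at most $\eps\lambda n/2$, and then $|B|>\eps\lambda n$ has conditional probability at most $e^{-\eps^2\lambda^2n/2}$. The same holds with $A$ and $B$ exchanged. By Lemma~\ref{lem:dense} and Corollary~\ref{cor:flat}, with probability $1-O(e^{-d^3})$ both sets are flat and $\min\{\bar b_A,\bar b_B\}\le1-2\eta$. A flat set with $\bar b_A\le\delta$ belongs to $\cS$. It therefore suffices to show that $\mu(A\in\cA)\le e^{-d^3}$, where
\[ \cA:=\{A\subset\cE:\ A\text{ is flat and }\delta<\bar b_A\le1-2\eta\}. \]

Let $A\in\cA$ and $f:=b_A-\bar b_A$. Then $\|f\|_2^2\le\|b_A\|_1$. Since $\bar b_A\ge e^{-\kappa}$, flatness gives $\|P^tf\|_2^2\le\|b_A\|_1e^{-\kappa}/d$. Also $Pf>\eta$ on $U(A)$. By~\eqref{eq:interp} and~\eqref{eq:t},
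\[ \eta^2|U(A)|\le\|Pf\|_2^2\le(e^{-\kappa}/d)^{1/t}\|b_A\|_1\le d^{-1/82}\|b_A\|_1 . \]
In view of~\eqref{eq:b}, Lemma~\ref{lem:finger} applies with $\psi_0=\bar\lambda n\delta$. Summing over all $T\subset\cE$ and using $\Xi(\lambda)\ge1$, we get
\[ \mu(A\in\cA)\le\exp\big(\lambda n\delta^2-\tfrac12\bar\lambda n\delta\big)\le\exp\big(-\tfrac14\bar\lambda n\delta\big)\le e^{-d^3}. \qedhere \]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:local} when $\kappa\ge\log^2d$}

Let $A\in\cS$. Then $\|b_A\|_2^2\le\|b_A\|_1$ and $\|P^tb_A\|_2^2\le2\delta\|b_A\|_1$. Since $t\le164\kappa/\log d$, \eqref{eq:interp} gives
\[ |U(A)|\le4\|Pb_A\|_2^2\le4(2\delta)^{1/t}\|b_A\|_1\le8d^{-c}\|b_A\|_1 . \]
Thus every member of $\cS$ satisfies $\lambda|U(A)|\le\psi(A)/4$.

Fix $x\in\cE$, and let $\cA_x$ be the family of $4$-linked sets $\Gamma\in\cS$ with $|\Gamma\cap S_2(x)|>d/4$. Suppose that $A\in\cS$ violates sparseness at $x$, and let $\Gamma$ be the union of the $2$-linked components of $A$ that meet $S_2(x)$. Then $\Gamma\in\cA_x$ and $\psi(A)=\psi(\Gamma)+\psi(A\setminus\Gamma)$. Consequently,
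\[ \mu\Big(A\in\cS,\ |A\cap S_2(x)|>\frac d{4p}\Big)\le\sum_{\Gamma\in\cA_x}\lambda^{|\Gamma|}e^{-\psi(\Gamma)}. \]

Let $\Gamma\in\cA_x$, and insert $\lceil d/4\rceil$ of its vertices one at a time into the empty set. Each of them has at most $d/2$ neighbors in common with the earlier ones, so by~\eqref{eq:insert} it raises $\psi$ by at least $\kappa/2$. Hence $\psi(\Gamma)\ge\kappa d/8$.

Every vertex of $\Gamma$ is within distance $2$ of $T(\Gamma)$. So $T(\Gamma)$ is $8$-linked and has a vertex within distance $4$ of $x$. There are at most $d^4(ed^8)^{s-1}\le d^{9s}$ such sets of size $s$. By Lemma~\ref{lem:finger}, the last sum is at most
\[ e^{-\kappa d/16}\sum_{s\ge1}\big(d^9\lambda e^{-\eta\kappa/4}\big)^s\le e^{-\kappa d/16}. \]
A union bound over $x$ completes the proof in this case. \qed

\subsection{Proof of Lemma~\ref{lem:local} when $\kappa<\log^2d$}

Now $t\le164\log d$. Write $M_j:=\|P^jb_A\|_\infty$. We first pass from $M_t$ to $M_3$, and then from $M_3$ to sparseness.

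Fix $x\in\cE$ and an even $j$ with $4\le j\le t$. Let $h:=P^j(x,\cdot)$ and $H:=\sum_vh_vq^{d_B(v)}$. Given $B$, the variable $P^j\1_A(x)=\sum_vh_v\sigma_v$ has independent terms and mean at most $\lambda H$. Its deviation from this conditional mean has $\|\cdot\|_*$-norm at most $\|h\|_2$. Changing the spin at $u\in\cO$ changes $H$ by at most $pd\cdot Ph(u)$. Bounded differences, applied given $A$, therefore yield
\[ \lambda\big\|H-\E[H\mid A]\big\|_*\le\lambda pd\,\|Ph\|_2\le C\kappa\|h\|_2 . \]
By~\eqref{eq:insert}, $\E[q^{d_B(v)}\mid A]\le e^{-\kappa/2}+2Pb_A(v)$. Using~\eqref{eq:walk} and a union bound, we conclude that with probability at least $1-\exp(-d^{3/2})$, for all such $x$ and $j$,
\[ P^j\1_A(x)\le\lambda\big(e^{-\kappa/2}+2M_{j+1}\big)+C\kappa d^{3/4}(j/d)^{j/2}. \]
Since $b_A\le pd\cdot P\1_A$ by~\eqref{eq:b}, on this event we have
\[ M_{j-1}\le\kappa^2\big(e^{-\kappa/2}+M_{j+1}+d^{7/4}(j/d)^{j/2}\big),\qquad j=4,6,\dots,t . \]
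If also $A\in\cS$, then $M_{t+1}\le M_t\le2\delta$, and iteration gives
\[ M_3\le3\kappa^t\delta+d^{7/4}\sum_{j=4,6,\dots,t}(\kappa^2j/d)^{j/2}\le3\kappa^{82}e^{-\eta\kappa/16}+d^{-1/5}\le\kappa^{-3}. \]
Here we used that $\kappa^t\le\kappa^{82}e^{82\kappa\log\kappa/\log d}\le\kappa^{82}e^{\eta\kappa/16}$, by~\eqref{eq:t}.

Next, fix $x\in\cE$, and for $v\in S_2(x)$ let $Y_v:=q^{d_{B\cap S_3(x)}(v)}$. Each such $v$ has $d-2$ neighbors in $S_3(x)$. As in~\eqref{eq:insert},
\[ \E[Y_v\mid A]\le\exp\Big(-\frac\kappa d\sum_{u\in S_3(x):\,u\sim v}(1-b_A(u))\Big)\le e^{-\kappa/3}+\frac2d\sum_{u\in S_3(x):\,u\sim v}b_A(u). \]
Each $u\in S_3(x)$ has three neighbors in $S_2(x)$ and satisfies $P^3(x,u)=6/d^3$. Hence $\E[\sum_vY_v\mid A]\le d^2(e^{-\kappa/3}+M_3)$. Finner's inequality with $r=3$ gives $\|\sum_v(Y_v-\E[Y_v\mid A])\|_*\le d$. Thus, outside an event of probability $O(\exp(-d^{3/2}))$, the condition $A\in\cS$ implies that
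\begin{equation}\label{eq:free}
\sum_{v\in S_2(x)}q^{d_B(v)}\le3d^2\kappa^{-3}\qquad\text{for all }x\in\cE .
\end{equation}

Finally, condition on a set $B$ that satisfies~\eqref{eq:free}. Then $|A\cap S_2(x)|$ is a sum of independent indicators with mean at most $3\lambda d^2\kappa^{-3}\le C\kappa^{-2}d/p$. By the Chernoff bound, it exceeds $d/(4p)$ with probability at most $(C\kappa^{-2})^{d/(4p)}\le\kappa^{-d/4}$. Since $n\kappa^{-d/4}\le\kappa^{-d/5}$, the lemma follows. \qed

\section{The critical window}\label{sec:window}

In this section we prove Theorem~\ref{thm:window}. Now $\kappa\to\theta/(1+\ell)$, so $t$ is bounded and Corollary~\ref{cor:flat} applies. Implicit constants may depend on $\theta$. We first show that $\Phi$ governs the model, and then find its maximizers. Define
\[ \phi_1(s):=\frac s{1+\lambda s},\qquad\phi_2(s):=\frac{\log(1+\lambda s)}\lambda,\qquad g(y):=\frac1{\ell+e^{\theta y}} . \]

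\subsection{Reduction to $\Phi$}

Suppose that a random set $B\subset\cO$ contains each $u$ independently, with probability $\pi(u)=O(\lambda)$. Then $q^{d_B(v)}$ is a product of $d$ independent variables in $[0,1]$. Its mean is $\prod_{u\sim v}(1-p\pi(u))=e^{-pd\,P\pi(v)}+O(1/d)$. Its variance is at most the sum of the variances of the factors, which is $O(p)$. On $[0,1]$ we have $|\phi_i'|\le1$ and $|\phi_i''|\le2\lambda$. Since $\lambda p=O(1/d)$, it follows that
\begin{equation}\label{eq:mf}
\E\phi_i\big(q^{d_B(v)}\big)=\phi_i\big(e^{-pd\,P\pi(v)}\big)+O(1/d),\qquad i=1,2 .
\end{equation}

The total weight of the configurations with a given odd part $B$ is
\[ W(B):=\lambda^{|B|}\exp\Big(\lambda\sum_{v\in\cE}\phi_2\big(q^{d_B(v)}\big)\Big). \]
Fix $y\in(0,1/\ell)$ and take $\pi\equiv\lambda y$. Let $\mathsf H$ be the binary entropy function, in natural units. Jensen's inequality and~\eqref{eq:mf} give
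\[ \log Z\ge n\mathsf H(\lambda y)+\E\log W(B)=\lambda n(\Phi(y)+o(1)). \]
Hence $\log Z\ge\lambda n(\sup\Phi-o(1))$.

Now sample from $\mu$, and let $y:=|B|/(\lambda n)$. With high probability $y=(1-\bar b_A)/(1+\lambda)+o(1)$, and $A$ is flat. By~\eqref{eq:interp}, flatness implies that $\|Pb_A-\bar b_A\|_2^2\le nd^{-2/t}=o(n)$. Thus, for all but $o(n)$ vertices $v\in\cE$,
\[ pd\,P\pi_A(v)=\kappa(1-Pb_A(v))=\theta y+o(1). \]
Apply~\eqref{eq:mf} conditionally on $A$, and use bounded differences. We find that, with high probability,
\begin{equation}\label{eq:typ}
y\le\frac1{1+\ell}+o(1)\qquad\text{and}\qquad\frac1n\sum_{v\in\cE}\phi_i\big(q^{d_B(v)}\big)=\phi_i(e^{-\theta y})+o(1),\quad i=1,2 .
\end{equation}
Given $B$, the size of $A$ is a sum of independent indicators with mean $\lambda\sum_v\phi_1(q^{d_B(v)})$. So the case $i=1$ shows that, with high probability,
\begin{equation}\label{eq:xy}
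|A|/(\lambda n)=g(y)+o(1).
\end{equation}
The case $i=2$, together with $\binom n{\lambda yn}\le e^{n\mathsf H(\lambda y)}$, shows that the sets $B$ of size $\lambda yn$ satisfying~\eqref{eq:typ} have total weight at most $\exp(\lambda n(\Phi(y)+o(1)))$. There are only $n+1=e^{o(\lambda n)}$ possible sizes. Comparing with the lower bound, we conclude that $\log Z=\lambda n(\sup\Phi+o(1))$ and that $\Phi(y)\to\sup\Phi$ in probability.

\subsection{The maximizers of $\Phi$}

We have $\Phi'(y)=\log(1/y-\ell)-\theta g(y)$, which has the sign of $G(y)-y$, where $G:=g\circ g$. It tends to $+\infty$ at $0$ and to $-\infty$ at $1/\ell$. So $\Phi$ attains its maximum, and every maximizer is a fixed point of $G$. The decreasing map $g$ has a unique fixed point $y_*$, and it exchanges the fixed points of $G$ below $y_*$ with those above $y_*$.

We use the standard argument based on the Schwarzian derivative~\cite{Singer}. The map $g$ is a M\"obius function of $e^{\theta y}$, so its Schwarzian derivative is $-\theta^2/2$. By the chain rule, $G'''/G'-\frac32(G''/G')^2<0$. As $G'>0$, the function $G'$ has no local minimum.

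Suppose that $G$ has a pair of fixed points $y_-<y_*<y_+=g(y_-)$. Then $G'$ takes the value $1$ on both sides of $y_*$, which forces $G'(y_*)>1$. A second such pair would give three points with $G'=1$, and hence a local minimum of $G'$. So there are two cases.
\begin{itemize}
\item If $|g'(y_*)|\le1$, then $y_*$ is the only maximizer.
\item If $|g'(y_*)|>1$, then $y_*$ is a strict local minimum of $\Phi$, and the maximizers belong to a unique pair $\{y_-,y_+\}$.
\end{itemize}
By~\eqref{eq:xy}, $\big||A|-|B|\big|/(\lambda n)$ converges in probability to $0$ in the first case, and to $y_+-y_->0$ in the second.

Finally, put $s:=\theta y_*$. Then $\theta=s(\ell+e^s)$ and $|g'(y_*)|=s/(1+\ell e^{-s})$, and both expressions are strictly increasing in $s$. The second equals $1$ exactly when $(s-1)e^s=\ell$, in which case $\theta=s^2e^s=\theta_*(\ell)$. This proves Theorem~\ref{thm:window}. \qed

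\section{Discussion and open questions}\label{sec:open}

Theorem~\ref{thm:hardcore} determines $\E Z(Q_{d,p},\lambda)$ up to a factor $1+o(1)$ once $\lambda pd$ exceeds a large constant. Below that constant, Theorem~\ref{thm:window} gives only the leading term of the logarithm. It would be interesting to have a complete expansion for every $\theta\ne\theta_*(\ell)$, and to know the width of the transition at $\theta_*(\ell)$.

Our results concern the first moment, and the typical value at the precision of Corollary~\ref{cor:typical}. We have not extended the formulas of~\cite{KS} for the higher moments. These involve several interacting copies of the model, and we do not know a substitute for the FKG inequality in that setting. The limiting distribution of $i(Q_{d,p})$ for small constant $p$ is also not addressed here.

Hadas and Peled~\cite{HP} conjecture that the critical fugacity of the hard-core model on $\mathbb Z^d$ is asymptotic to $e/(2d)$. Theorem~\ref{thm:window} proves the analogous statement for the hypercube. Discrete tori of even side length also admit reflections through sites, and one may ask whether a version of Lemma~\ref{lem:reflect} can settle their conjecture.

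\end{document}
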